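# Lossless Vertex Expanders from Elementary Matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short, self-contained proof of the theorem of Hsieh, Lubotzky, Mohanty, Reiner, and Zhang that constant-degree two-sided lossless vertex expanders can be constructed explicitly. For every $\varepsilon>0$ and all degrees $d_L,d_R\ge d_0=O(\varepsilon^{-9})$, we construct $(d_L,d_R)$-biregular graphs in which small sets on either side have a $1-\varepsilon$ fraction of the largest possible number of neighbors. The graphs carry a free action of a group of linear size.

Each graph is a lift of one constant-sized random graph. Its edges are colored so that any two colors span components of bounded size, and so every collision can be analyzed inside the random graph. The proof uses no Ramanujan graphs and takes no expander as a black box.

## 1 Introduction

This paper gives an elementary construction of constant-degree lossless vertex expanders. A family of $d$-regular graphs has *$\gamma$-vertex expansion* if, for some constant $\eta>0$, every set $S$ containing at most an $\eta$ fraction of the vertices has at least $\gamma d|S|$ neighbors. We reprove the following result of Hsieh, Lubotzky, Mohanty, Reiner, and Zhang [HLMRZ25].

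**Theorem 1** (Constant-degree lossless expanders). *Let $\varepsilon>0$ and let $d\ge d_0(\varepsilon)$ be any integer. An infinite family of $d$-regular graphs with $(1-\varepsilon)$-vertex expansion can be constructed in deterministic polynomial time.*

We also recover the stronger forms proved in [HLMRZ25]: two-sided expansion with any constant imbalance, graphs on $\Theta(n)$ vertices for every $n$ (Theorem 2.2), and a free action by a group of linear size (Appendix A). In addition, our $d_0$ is polynomial in $1/\varepsilon$ and independent of the imbalance.

### 1.1 History of vertex expanders

**One-sided constructions.** Sipser and Spielman [SS96] showed that lossless expansion yields good codes with linear-time decoding. Kahale [Kah95] proved that Ramanujan graphs have vertex expansion close to $1/2$, and that eigenvalue bounds cannot give more. Capalbo, Reingold, Vadhan, and Wigderson [CRVW02] constructed bipartite graphs that are lossless from one side. Golowich [Gol23] and Cohen, Roth, and Ta-Shma [CRT23] found simpler one-sided constructions, the latter from high-dimensional expanders.

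**Two-sided constructions.** Building on Alon and Capalbo [AC02], Hsieh, McKenzie, Mohanty, and Paredes [HMMP24] introduced the tripartite line product, which overlays many copies of a small gadget graph. With Ramanujan simplicial complexes as the base, this product gives two-sided $(3/5-\varepsilon)$-expansion [HLMOZ25]. With Ramanujan cubical complexes it gives Theorem 1 [HLMRZ25]. That proof combines the Ramanujan property of the graphs of [LPS88], unique factorization of quaternions, the Hadamard code, and an entropy bound on subcubes.

To our knowledge, the later two-sided constructions of constant degree are variants of that one. Wills, Lin, Zhang, and Hsieh [WLZH26] adapt it to a different gadget. Aharon-Holzman, Ilan, Reiner, and Ta-Shma [AIRT26] carry it out over $2$-groups, still with Ramanujan graphs, to obtain adjacency matrices of full rank.

### 1.2 Subgroup systems

In place of a cubical complex we use a large finite group $\Gamma$ with subgroups $K_1,\dots,K_k$ such that:

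1. any *two* of them generate a subgroup that embeds in a fixed quotient $\bar\Gamma$ of constant size;
2. for any *three* of them, the product of their averaging operators is close to averaging over all of $\Gamma$.

To obtain these, take $r=\binom k2$ groups of elementary matrices arranged in a cycle. Together they generate a large group, but any $r-1$ of them generate a group of bounded size. Label them by the pairs in $[k]$, and let $K_i$ be generated by those whose label avoids $i$. Then $K_i$ and $K_j$ both omit the group labeled $\{i,j\}$. No group is omitted by three of the $K_i$, because a pair cannot contain three indices.

The matrix groups are a variant of those of Ershov and Jaikin-Zapirain [EJ10] and Kaufman and Oppenheim [KO18]; see also [HS24]. The estimates we need about them are known in substance. Section 4 credits them and proves them in full.

### 1.3 Our construction of lossless expanders

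Each side of our graph consists of a constant number of copies of $\Gamma$. The edges have $k$ colors, and an edge of color $i$ stays inside a coset of $K_i$. We first choose such a graph over $\bar\Gamma$, at random, and then pull it back to $\Gamma$.

The result can be read as a tripartite line product [HMMP24] whose middle vertices are the cosets, except that the gadget varies from coset to coset. The new ingredients are the choice of subgroups above and the use of a single random graph to control collisions between different cosets.

### 1.4 Overview of the analysis

As in [Gol23, HMMP24, HLMOZ25, HLMRZ25], we separate the places where a small set $S$ is dense from those where it is sparse. Call an edge leaving $S$ *light* if $S$ is sparse in the coset containing that edge.

**Most edges are light.** By property 2, very few points of $S$ lie in dense cosets of three different colors. So only about a $2/k$ fraction of the edges are not light.

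**Light edges rarely collide.** A collision involves two edges, hence at most two colors. By property 1, it takes place in a piece of the graph that is copied from the random graph over $\bar\Gamma$. A union bound there allows only $O_k(|S|)$ collisions, however large the degree is.

In [HLMRZ25], collisions between gadgets are bounded spectrally. This confines the degree of a gadget of size $D$ to roughly the range from $D^{1/4}$ to $D^{3/8}$, and strong eigenvalue bounds are needed to make that range nonempty. Here the cosets may be chosen as large as we like after the degree is fixed, so crude estimates suffice.

### 1.5 Discussion and future directions

We have not optimized the exponents, and the constant-sized graph is very large. The question in [HLMRZ25] of constructing ultra-lossless edge expanders is not answered here, since a two-colored component of our graph retains about a $2/k$ fraction of its edges.

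## 2 Construction of lossless vertex expanders

**Definition 2.1.** A $(d_L,d_R)$-biregular bipartite graph on $L\sqcup R$ is a *two-sided $\gamma$-vertex expander up to density $\eta$* if

- $|N(S)|\ge\gamma d_L|S|$ for all $S\subseteq L$ with $|S|\le\eta|L|$, and
- $|N(S)|\ge\gamma d_R|S|$ for all $S\subseteq R$ with $|S|\le\eta|R|$.

**Theorem 2.2.** *Let $\varepsilon\in(0,1]$, and let $d_L,d_R\ge 2\lceil4/\varepsilon\rceil^9$ be integers. There is an $\eta=\eta(d_L,d_R)>0$ and a deterministic algorithm that, given $n$, runs in time $\mathrm{poly}(n)$ and outputs a simple $(d_L,d_R)$-biregular graph on $\Theta(n)$ vertices that is a two-sided $(1-\varepsilon)$-vertex expander up to density $\eta$.*

Here $\varepsilon,d_L,d_R$ are constants, and the implied constants may depend on them.

**Remark 2.3.** Theorem 1 is the case $d_L=d_R=d$. A set containing at most an $\eta/2$ fraction of all vertices has density at most $\eta$ on each side, and its two parts have disjoint neighborhoods.

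Both the gadget and the final graph have the following form. Throughout, cosets are left cosets. For $a\in[d_R]$ and $b\in[d_L]$, let $c(a,b)\in[k]$ be congruent to $a+b$ modulo $k$.

**Definition 2.4** (Coset lift). Let $\Gamma$ be a finite group with subgroups $K_1,\dots,K_k$. A *coset lift* over $\Gamma$ is specified by permutations $\pi_{ab}$ of $\Gamma$, for $a\in[d_R]$ and $b\in[d_L]$, such that
$$\pi_{ab}(g)\in gK_{c(a,b)}\qquad\text{for all }g\in\Gamma .$$
Its sides are $L=\Gamma\times[d_R]$ and $R=\Gamma\times[d_L]$. For each triple $(g,a,b)$ it has an edge from $(g,a)\in L$ to $(\pi_{ab}(g),b)\in R$. We name this edge by its triple and give it *color* $c(a,b)$.

A coset lift is simple and $(d_L,d_R)$-biregular. Each left vertex has at most $d_L/k+1$ edges of each color. Exchanging the sides and inverting the permutations gives another coset lift, so every definition made for the left side also applies to the right side.

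### 2.1 Base and gadget constructions

**Notation and parameters.** We give $\mathbb C^\Gamma$ its standard inner product and use the operator norm for operators. For a subgroup $K\le\Gamma$, let
$$(P_Kf)(g)=\frac1{|K|}\sum_{h\in K}f(gh).$$
This is the orthogonal projection onto the functions that are constant on cosets of $K$. We fix
$$k=\lceil 4/\varepsilon\rceil,\qquad r=\binom k2,\qquad C=20(r^3+2).$$
We let $q$ be the least prime with $q\ge(d_Ld_R)^{40}$, and set
$$\lambda=24r^2q^{-1/2},\qquad \delta=q^{-1/10},\qquad \eta=1/q .$$
Since $d_L,d_R\ge2k^9$, we have
$$q^{1/20}\ge k^5d_Ld_R. \tag{1}$$

**Base construction.** The following lemma is proved in Section 4.

**Lemma 2.5.** *Given $n$, one can construct in time $\mathrm{poly}(n)$ a group $\Gamma$ of order $\Theta(n)$, subgroups $K_1,\dots,K_k$, and a homomorphism $\varphi$ from $\Gamma$ onto a group $\bar\Gamma$ of order at most $q^{r^3}$, such that:*

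1. ***(pairs are local)*** *$\varphi$ is injective on $\langle K_i,K_j\rangle$ for all $i\ne j$;*
2. ***(triples mix)*** *$\|P_{K_i}P_{K_j}P_{K_\ell}-P_\Gamma\|\le\lambda$ for all distinct $i,j,\ell$.*

**Gadget construction.** The gadget controls collisions among light edges, which we now define.

**Definition 2.6** (Light edges and loss). In a coset lift, let $S\subseteq L$ and let $T$ be its projection to the group. Color $i$ is *heavy* at a group element $g$ if $|T\cap gK_i|>\delta|K_i|$. We write $\mathrm{Light}(S)$ for the set of edges $(g,a,b)$ such that $(g,a)\in S$ and $c(a,b)$ is not heavy at $g$.

For a set $F$ of edges, $\mathrm{loss}(F)$ is $|F|$ minus the number of distinct right endpoints of $F$. Adding edges never decreases the loss.

The next lemma is proved in Section 3. It places no restriction on the size of $S$.

**Lemma 2.7.** *Over any group of order at most $q^{r^3}$ with any $k$ subgroups, there is a coset lift $H$ such that every set $S$ of left vertices satisfies*
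$$\mathrm{loss}(\mathrm{Light}(S))\le 2C|S|,$$
*and such that the same holds with the sides exchanged.*

### 2.2 Proof of Theorem 2.2

Take $\Gamma$, $K_i$ and $\varphi$ from Lemma 2.5. Apply Lemma 2.7 to $\bar\Gamma$ and the subgroups $\varphi(K_i)$ to get a coset lift $H$, with permutations $\sigma_{ab}$. Exhaustive search finds $H$ in constant time.

Write $c=c(a,b)$. By Lemma 2.5(1), $\varphi$ maps each coset $gK_c$ bijectively onto a coset of $\varphi(K_c)$, and $\sigma_{ab}$ permutes the latter coset. Hence there is a unique permutation $\pi_{ab}$ of $\Gamma$ with
$$\pi_{ab}(g)\in gK_c\qquad\text{and}\qquad\varphi(\pi_{ab}(g))=\sigma_{ab}(\varphi(g)). \tag{2}$$
The algorithm outputs the coset lift $Z$ given by these permutations. It has $(d_L+d_R)|\Gamma|=\Theta(n)$ vertices.

The inverse permutations also satisfy (2), so by symmetry it suffices to treat the left side. Fix $S\subseteq L$ with $|S|\le\eta|L|$, and let $T$ be its projection to $\Gamma$. By (1),
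$$|T|\le|S|\le d_R|\Gamma|/q\le\lambda|\Gamma|.$$

**Most edges are light.**

**Claim 2.8.** $|\mathrm{Light}(S)|\ge(d_L-2d_L/k-3)\,|S|$.

*Proof.* Fix distinct colors $i,j,\ell$, and let $W\subseteq\Gamma$ be the set of elements at which all three are heavy. Abbreviate $P_{K_i}$ to $P_i$. Each of $P_i1_T$, $P_j1_T$, $P_\ell1_T$ is pointwise at least $\delta1_W$. Since $P_j$ is an orthogonal projection with nonnegative entries,
$$\delta^2\|P_j1_W\|^2=\delta^2\langle1_W,P_j1_W\rangle\le\langle P_i1_T,P_jP_\ell1_T\rangle\le\frac{|T|^2}{|\Gamma|}+\lambda|T|\le2\lambda|T|,$$
where the second inequality is Lemma 2.5(2). By Cauchy–Schwarz,
$$\delta|W|\le\langle1_W,P_j1_T\rangle=\langle P_j1_W,1_T\rangle\le\|P_j1_W\|\sqrt{|T|}.$$
Together these give $|W|\le\sqrt{2\lambda}\,\delta^{-2}|T|\le7rq^{-1/20}|S|$.

Now sum over the $\binom k3$ triples of colors. By (1), at most $k^5q^{-1/20}|S|\le|S|/(d_Ld_R)$ elements $g$ have three or more heavy colors. These account for at most $|S|$ edges $(g,a,b)$. Every vertex of $S$ over any other element has at most $2(d_L/k+1)$ edges that are not light. $\square$

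**Light edges rarely collide.**

**Claim 2.9.** $\mathrm{loss}(\mathrm{Light}(S))\le2Cr|S|$.

*Proof.* Let $F_{ij}$ consist of the edges of $\mathrm{Light}(S)$ with color $i$ or $j$. Then
$$\mathrm{loss}(\mathrm{Light}(S))\le\sum_{i<j}\mathrm{loss}(F_{ij}). \tag{3}$$
To see this, consider a right vertex that receives $\mu_j$ light edges of color $j$ for each $j$, with some $\mu_i\ge1$. It contributes $\sum_j\mu_j-1$ to the left side of (3). The pairs containing $i$ contribute $\sum_{j\ne i}(\mu_i+\mu_j-1)$ to the right side, which is at least as large.

Fix $i<j$. For a coset $Y$ of $\langle K_i,K_j\rangle$, let $S_Y=S\cap(Y\times[d_R])$, and let $F_Y$ consist of the edges of $F_{ij}$ that leave $S_Y$. These edges end in $Y\times[d_L]$, so
$$\mathrm{loss}(F_{ij})=\sum_Y\mathrm{loss}(F_Y).$$

Apply $\varphi$ to the group coordinate, and let $\bar S_Y$ and $\bar F_Y$ be the images of $S_Y$ and $F_Y$ in $H$. By Lemma 2.5(1), $\varphi$ is injective on $Y$. With (2), this shows that $\bar F_Y$ is an isomorphic copy of $F_Y$, so the two have the same loss.

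Moreover, for $g\in Y$ and $c\in\{i,j\}$ we have $gK_c\subseteq Y$, and so
$$|\varphi(T\cap Y)\cap\varphi(gK_c)|=|T\cap gK_c|.$$
Since $\varphi(T\cap Y)$ is the projection of $\bar S_Y$ and $|\varphi(K_c)|=|K_c|$, it follows that $\bar F_Y\subseteq\mathrm{Light}(\bar S_Y)$. Lemma 2.7 now gives $\mathrm{loss}(F_Y)\le2C|S_Y|$. Summing over $Y$, and then over the $r$ pairs in (3), proves the claim. $\square$

Since $k\ge4$ and $r\le k^2/2$, we have $2Cr+3=40r^4+80r+3\le4k^8\le2d_L/k$. The two claims therefore give
$$|N(S)|\ge|\mathrm{Light}(S)|-\mathrm{loss}(\mathrm{Light}(S))\ge(1-4/k)\,d_L|S|\ge(1-\varepsilon)\,d_L|S|.\qquad\blacksquare$$

## 3 The random gadget

*Proof of Lemma 2.7.* Call the subgroups $K_1,\dots,K_k$. For every $(a,b)$ and every coset of $K_{c(a,b)}$, let $\sigma_{ab}$ act on that coset by an independent, uniformly random permutation.

Fix a set $S$ of $s\ge1$ left vertices, and let $F=\mathrm{Light}(S)$. As a set of triples, $F$ does not depend on the random choices. By the definition of light edges:

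$(*)$ For each $(a,b)$, at most a $\delta$ fraction of the elements $g$ of any coset of $K_{c(a,b)}$ have $(g,a,b)\in F$.

**Candidate collisions.** A *candidate* is a triple $(e,e',y)$ in which $e=(g,a,b)$ and $e'=(g',a',b)$ are distinct edges of $F$, of colors $c$ and $c'$ say, and $y\in gK_c\cap g'K_{c'}$. It *occurs* if both edges end at $(y,b)$. Its *weight* is $4/(|K_c||K_{c'}|)$.

There are at most $d_Ls$ choices of $e$, then $|K_c|$ choices of $y$, and $d_R$ choices of $a'$. After that, $(*)$ leaves at most $\delta|K_{c'}|$ choices of $g'\in yK_{c'}$. So the total weight $w$ of all candidates satisfies
$$w\le4\delta d_Ld_R\,s\le4q^{-1/20}s,$$
where the last step uses (1).

**Union bound.** Let $p=Cs$. The $\mu\ge1$ edges of $F$ at a right vertex contain $\lfloor\mu/2\rfloor\ge(\mu-1)/2$ disjoint pairs. Hence if $\mathrm{loss}(F)\ge2p$, then some $p$ candidates involving $2p$ distinct edges all occur.

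Fix $p$ candidates involving $2p$ distinct edges, and reveal the right endpoints of these edges one at a time. By $(*)$ and $\delta\le1/2$, the endpoint of an edge of color $c$ is conditionally uniform among at least $|K_c|/2$ possibilities. So the probability that all $p$ candidates occur is at most the product of their weights. Summing over the sets of $p$ candidates, and using $p!\ge(p/3)^p$ and $C\ge12$,
$$\Pr[\mathrm{loss}(F)\ge2Cs]\le\frac{w^p}{p!}\le\left(\frac{12\,q^{-1/20}}{C}\right)^{Cs}\le q^{-(r^3+2)s}.$$

There are at most $(q^{r^3}d_R)^s\le q^{(r^3+1)s}$ sets of size $s$. The left side therefore fails with probability at most $\sum_{s\ge1}q^{-s}<1/2$. The inverse permutations are also independent and uniform, so the same bound holds for the right side. Some choice succeeds on both sides. $\blacksquare$

## 4 Subgroup systems from elementary matrices

It remains to prove Lemma 2.5. We need one lemma of linear algebra and one matrix computation.

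### 4.1 Almost commuting projections

The first half of the following proof is the local-to-global spectral argument that goes back to Garland [Gar73]; see [DJ02, EJ10, Kas11] for versions in terms of angles between subspaces. Estimates like its conclusion appear for high-dimensional expanders in [DD19, GLL22].

**Lemma 4.1.** *Let $\Pi_1,\dots,\Pi_r$ be orthogonal projections on a finite-dimensional inner product space. For $I\subseteq[r]$, let $\Pi_I$ be the orthogonal projection onto $\bigcap_{u\in I}\operatorname{im}\Pi_u$. Suppose that $\|\Pi_u\Pi_v-\Pi_{\{u,v\}}\|\le\gamma$ for all $u\ne v$. Then every product $M=\Pi_{u_1}\cdots\Pi_{u_p}$, with repetitions allowed, satisfies*
$$\|M-\Pi_I\|\le4rp\gamma,\qquad\text{where }I=\{u_1,\dots,u_p\}.$$

*Proof.* We may assume $r\gamma\le1/2$, since otherwise the bound exceeds $2$. Let $Q_u=\mathrm{Id}-\Pi_u$ and $\Delta=\sum_{u\in I}Q_u$. The operator $\Delta$ is positive semidefinite with kernel $\operatorname{im}\Pi_I$.

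**$\Delta$ has a spectral gap.** Fix $u\ne v$. The space $V=\ker\Pi_{\{u,v\}}$ is invariant under $\Pi_u$ and $\Pi_v$. For a unit vector $f\in V$, put $f_u=\Pi_uf$, $f_v=\Pi_vf$ and $\theta=\|f_u\|^2+\|f_v\|^2$. Since $f_v\in V$,
$$|\langle f_u,f_v\rangle|=|\langle f_u,(\Pi_u\Pi_v-\Pi_{\{u,v\}})f_v\rangle|\le\gamma\|f_u\|\|f_v\|\le\gamma\theta/2.$$
Thus $\theta=\langle f,f_u+f_v\rangle\le\|f_u+f_v\|\le\sqrt{(1+\gamma)\theta}$, which gives $\theta\le1+\gamma$. Hence $\langle f,(Q_u+Q_v)f\rangle=2-\theta\ge1-\gamma$.

Since $Q_u+Q_v$ vanishes on $V^\perp$, we obtain $(Q_u+Q_v)^2\succeq(1-\gamma)(Q_u+Q_v)$. Equivalently,
$$Q_uQ_v+Q_vQ_u\succeq-\gamma(Q_u+Q_v).$$
Summing over the pairs in $I$ gives $\Delta^2\succeq(1-r\gamma)\Delta\succeq\Delta/2$. So every nonzero eigenvalue of $\Delta$ is at least $1/2$, and
$$\|(\mathrm{Id}-\Pi_I)f\|\le2\|\Delta f\|\qquad\text{for all }f. \tag{4}$$

**$\Delta M$ is small.** Swapping two adjacent factors in a product of the $\Pi_u$ changes it by at most $2\gamma$ in norm. For $u\in I$, fewer than $p$ swaps bring a factor $\Pi_u$ to the left end of $M$, where $Q_u$ annihilates it. Hence $\|Q_uM\|\le2p\gamma$, and so $\|\Delta M\|\le2rp\gamma$. Finally $\Pi_IM=\Pi_I$, so (4) gives
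$$\|M-\Pi_I\|=\|(\mathrm{Id}-\Pi_I)M\|\le2\|\Delta M\|\le4rp\gamma.\qquad\square$$

### 4.2 Elementary matrices

For $m\ge r$, consider $r\times r$ matrices over $\mathbb F_q[t]/(t^m)$, with indices read modulo $r$. Note that $r\ge6$. Let $E_{u,v}$ denote the matrix units, and define
$$x_u(\alpha)=\mathrm{Id}+\alpha tE_{u,u+1},\qquad X_u=\{x_u(\alpha):\alpha\in\mathbb F_q\},\qquad\Gamma_m=\langle X_1,\dots,X_r\rangle .$$
Each $X_u$ is a subgroup of order $q$. Let $\Pi_u=P_{X_u}$, acting on $\mathbb C^{\Gamma_m}$. Then $\Pi_I$ is the averaging operator of the subgroup generated by the $X_u$ with $u\in I$.

The next lemma is the standard angle bound for the Heisenberg group [EJ10].

**Lemma 4.2.** *For all $u\ne v$, we have $\|\Pi_u\Pi_v-\Pi_{\{u,v\}}\|\le q^{-1/2}$.*

*Proof.* Let $(\rho(h)f)(g)=f(gh)$. This is a unitary representation, and $\Pi_u$ is the average of $\rho$ over $X_u$. If $v\ne u\pm1$, then $X_u$ and $X_v$ commute elementwise. So do their projections, and $\Pi_u\Pi_v=\Pi_{\{u,v\}}$.

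After taking adjoints if necessary, it remains to bound $\Pi_v\Pi_u-\Pi_{\{u,v\}}$ for $v=u+1$. Let $z=\mathrm{Id}+t^2E_{u,u+2}$. Direct multiplication shows that $z^q=\mathrm{Id}$, that $z$ commutes with $X_u$ and $X_v$, and that
$$x_u(1)\,x_v(\beta)=x_v(\beta)\,x_u(1)\,z^\beta\qquad(\beta\in\mathbb F_q). \tag{5}$$
The eigenspaces of $\rho(z)$ are mutually orthogonal and invariant under $X_u$ and $X_v$. We may therefore work in one eigenspace, whose eigenvalue $\omega$ satisfies $\omega^q=1$.

If $\omega=1$, then the actions of $X_u$ and $X_v$ commute by (5), and again $\Pi_v\Pi_u=\Pi_{\{u,v\}}$.

If $\omega\ne1$, then $\Pi_{\{u,v\}}=0$ on this eigenspace, because $z\in\langle X_u,X_v\rangle$. Let $f$ be a vector in the eigenspace that is fixed by $X_u$. By (5), $\rho(x_u(1))$ multiplies $\rho(x_v(\beta))f$ by $\omega^\beta$. These $q$ scalars are distinct since $q$ is prime, so the $q$ vectors $\rho(x_v(\beta))f$ are orthogonal. Their average $\Pi_vf$ thus has norm $q^{-1/2}\|f\|$. $\square$

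### 4.3 Proof of Lemma 2.5

Let $m\ge r$ be least such that $|\Gamma_m|\ge n$; we check below that it exists. Set $\Gamma=\Gamma_m$ and $\bar\Gamma=\Gamma_r$, and let $\varphi$ be reduction modulo $t^r$. Counting matrices gives $|\bar\Gamma|\le q^{r^3}$.

Label the indices $u\in[r]$ bijectively by the two-element subsets of $[k]$. Let $I_i$ be the set of indices whose label does not contain $i$, and put
$$K_i=\langle X_u:u\in I_i\rangle .$$

**Pairs are local.** The index labeled $\{i,j\}$ lies in neither $I_i$ nor $I_j$. After a cyclic shift of the coordinates we may assume that this index is $r$. Then $\langle K_i,K_j\rangle\subseteq\langle X_1,\dots,X_{r-1}\rangle$. This lies in the group of upper unitriangular matrices whose $(u,v)$ entry belongs to $\mathbb F_q\,t^{v-u}$ for all $u<v$. These exponents are less than $r$, so reduction modulo $t^r$ is injective on that group.

**Triples mix.** We apply Lemma 4.1 with $\gamma=q^{-1/2}$, as Lemma 4.2 allows. Let $M_i$ be the product of the $\Pi_u$ with $u\in I_i$, in any order. Then $\|M_i-P_{K_i}\|\le4r^2\gamma$. All these operators have norm at most $1$, so
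$$\|P_{K_i}P_{K_j}P_{K_\ell}-M_iM_jM_\ell\|\le12r^2\gamma .$$
No label contains all of $i,j,\ell$, so $I_i\cup I_j\cup I_\ell=[r]$. Thus $M_iM_jM_\ell$ is a product of at most $3r$ projections in which every $\Pi_u$ appears. By Lemma 4.1 again, it is within $12r^2\gamma$ of $\Pi_{[r]}=P_\Gamma$. The two errors add up to $\lambda$.

**Size and running time.** Consider $h=x_1(1)x_2(1)\cdots x_r(1)$ as a matrix over $\mathbb F_q[t]$. When this product is expanded, the only terms that contribute to the diagonal are $\mathrm{Id}$ and $t^rE_{1,1}$. So $h$ has trace $r+t^r$. The trace of a matrix of finite order is a sum of roots of unity, hence algebraic over $\mathbb F_q$. Therefore $h$ has infinite order.

The matrices $h^0,\dots,h^{n-1}$ are distinct and have entries of degree less than $rn$, so $|\Gamma_{rn}|\ge n$. Hence $m$ exists and is at most $rn$.

If $m=r$, then $|\Gamma|\le q^{r^3}$. Otherwise the kernel of $\Gamma_m\to\Gamma_{m-1}$ has at most $q^{r^2}$ elements, so $|\Gamma|<q^{r^2}n$. In both cases $|\Gamma|=\Theta(n)$. Breadth-first search from the identity lists each of $\Gamma_r,\dots,\Gamma_m$, and the subgroups $K_i$, in time $\mathrm{poly}(n)$. $\blacksquare$

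## A Free group action

The quantum LDPC codes of Lin and M. Hsieh [LH22] require two-sided lossless expanders of prescribed imbalance with a free group action. The existence of such graphs is their Conjecture 10, first proved in [HLMRZ25]. Our graphs have this property as well.

**Proposition A.1.** *The group $\Lambda=\ker\varphi$ has order $\Theta(n)$. It acts on $Z$ by automorphisms that preserve the two sides, and the action is free on both vertices and edges.*

*Proof.* We have $|\Lambda|=|\Gamma|/|\bar\Gamma|=\Theta(n)$. Let $\nu\in\Lambda$ act on each side by left multiplication of the group coordinate. The element $\nu\pi_{ab}(g)$ lies in $\nu gK_{c(a,b)}$, and its image under $\varphi$ is $\sigma_{ab}(\varphi(\nu g))$. By uniqueness in (2), it equals $\pi_{ab}(\nu g)$. So $\nu$ carries the edge $(g,a,b)$ to the edge $(\nu g,a,b)$. The action is free because $\nu g=g$ forces $\nu=\mathrm{Id}$. $\square$
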